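# Radon transforms of high codimension near $L^1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that maximal functions and maximally truncated Hilbert transforms along curves of finite type in $\mathbb R^d$ are of weak type $L\log\log L$, in every dimension. For $d\ge3$ this improves the $L\log L$ bound of Christ and Stein and answers a question of Seeger, Tao and Wright. The same estimate holds for all polynomial maps with separated variables. For smooth finite type surfaces of dimension at least two we show that, in every codimension, the $L\log L$ bound cannot in general be improved.

## 1. Introduction

Fix a smooth $n$-dimensional submanifold $\Sigma$ of $\mathbb R^d$, $1\le n<d$, and a measure $\mu$ on $\Sigma$ with a $C_c^\infty$ density. We work under the following hypothesis.

**Finite type assumption.** *No affine hyperplane has contact of infinite order with $\Sigma$.*

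For a curve this says that at each point the derivatives of a parametrization span $\mathbb R^d$. In all cases it implies that $\widehat\mu$ decays like a negative power.

Let $P$ be a real matrix whose spectrum lies in the open right half plane, and put $\delta_k=2^{kP}$. The dilate $D_k\nu$ of a measure $\nu$ is given by $\langle D_k\nu,f\rangle=\langle\nu,f(\delta_k\cdot)\rangle$. With $\mu_k=D_k\mu$ we consider

$$\mathcal Mf=\sup_{k\in\mathbb Z}|\mu_k*f|,\qquad T^*f=\sup_{K_1\le K_2}\Big|\sum_{k=K_1}^{K_2}\mu_k*f\Big|. \tag{1.1}$$

The operator $T^*$, and the singular Radon transform $Tf=\sum_k\mu_k*f$ which it controls, are considered only when $\int d\mu=0$.

The $L^p$ theory, $1<p<\infty$, was developed in [12], [17], [9] and [6]. Near $L^1$, Christ and Stein [7] obtained a local estimate from $L\log L$ to $L^{1,\infty}$. A global version, which needs only the decay of $\widehat\mu$, is [14, Corollary 3.1]. Seeger, Tao and Wright [14] replaced $L\log L$ by $L\log\log L$ for hypersurfaces whose Gaussian curvature does not vanish to infinite order. Their proof uses pointwise bounds for the convolution of $\mu$ with its reflection. In high codimension that convolution is a singular measure. At the end of [14, §5] they ask whether $L\log L$ can be improved in this case, in particular for curves in three or more dimensions.

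For the sphere with isotropic dilations, Cladek and Krause [8] have since gone below $L\log\log L$. Estimates from Hardy spaces to $L^{1,\infty}$ are due to Christ [5], Heo [10], and Seeger and Wright [15]. By the work of Ko, Lee and Oh [11], the theorem in [15] applies to isotropic dilates of finite type curves. These estimates require cancellation in $f$, and for space curves no Orlicz bound better than $L\log L$ seems to have been known. Recently Zhou [18] and Cen, Hong and Wu [4] showed that Fourier decay alone does not imply weak type $(1,1)$. Their measures are not smooth densities on submanifolds.

We use the terminology of [14].

**Definition.** Let $\Phi:[0,\infty)\to[0,\infty)$ be convex with $\Phi(0)=0$. An operator $S$ is *of weak type $\Phi(L)$* if, for some $C$ and all $f$ and $\alpha>0$,

$$|\{|Sf|>\alpha\}|\le\int\Phi(C|f|/\alpha)\,dx .$$

*Weak type $L\log\log L$* refers to $\Phi(t)=t\log\log(e^2+t)$.

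Our first result answers the question for curves.

**Theorem 1.1.** *Let $\Sigma$ be a curve of finite type in $\mathbb R^d$, and let the dilation group be arbitrary. Then $\mathcal M$ and $T^*$ are of weak type $L\log\log L$.*

Homogeneity is not needed. Let $\Gamma$ be a smooth map from $\mathbb R^n$ to $\mathbb R^d$, and let $K(y)=\Omega(y/|y|)|y|^{-n}$ with $\Omega$ smooth and of mean zero. Set

$$M_\Gamma f(x)=\sup_{\rho}\rho^{-n}\int_{|y|\le\rho}|f(x-\Gamma(y))|\,dy,$$

$$H^*_\Gamma f(x)=\sup_{0<\rho'<\rho}\Big|\int_{\rho'<|y|<\rho}f(x-\Gamma(y))K(y)\,dy\Big|,$$

and let $H_\Gamma$ be the corresponding principal value integral. The *local* operators are obtained by requiring $\rho\le1$. For $n=1$ we take $K(t)=1/t$, so that $H_\Gamma$ is the Hilbert transform along $\Gamma$.

**Theorem 1.2.** *Let $\Gamma$ be a smooth curve with $\Gamma(0)=0$ whose derivatives at $0$ span $\mathbb R^d$. Then the local operators $M_\Gamma$ and $H_\Gamma^*$ are of weak type $L\log\log L$.*

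**Theorem 1.3.** *Let $\Gamma(y)=\Gamma_1(y_1)+\dots+\Gamma_n(y_n)$, where the $\Gamma_i:\mathbb R\to\mathbb R^d$ are polynomials of degree at most $D$. Then the global operators $M_\Gamma$ and $H^*_\Gamma$ are of weak type $L\log\log L$, with a constant depending only on $n$, $D$ and $\Omega$.*

The case $n=1$ includes the moment curve $(t,t^2,\dots,t^d)$ studied in [7]. For $n\ge2$, Theorem 1.3 applies to the cylinder

$$\Gamma_0(t,u,v)=(t,t^2,\dots,t^{d-n+1},u,v),\qquad t,u\in\mathbb R,\ v\in\mathbb R^{n-2}.$$

Smooth perturbations of this cylinder show that, for general submanifolds, the answer to the question is negative.

**Theorem 1.4.** *Let $2\le n<d$, and suppose that $\Phi(t)=o(t\log t)$ as $t\to\infty$.*

*(a) There is an $n$-dimensional submanifold $\Sigma\subset\mathbb R^d$ of finite type such that, with isotropic dilations, $\mathcal M$ is not of weak type $\Phi(L)$ for some $\mu\ge0$, and $T$ is not of weak type $\Phi(L)$ for some $\mu$ of mean zero.*

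*(b) There is a smooth $\Gamma$, with the same Taylor series at the origin as $\Gamma_0$, for which the local operators $M_\Gamma$ and $H_\Gamma$, with $K(y)=y_1|y|^{-n-1}$, are not of weak type $\Phi(L)$.*

### 1.5 Remarks and examples

**1.5.1.** Let $\Gamma$ be as in Theorem 1.2 and let $f$ be locally in $L\log\log L$. Approximating $f$ by test functions, one finds that $(2\rho)^{-1}\int_{-\rho}^\rho f(x-\Gamma(t))\,dt\to f(x)$ almost everywhere as $\rho\to0$. Likewise the local principal value $H_\Gamma f$ exists almost everywhere.

**1.5.2.** Theorem 1.2 holds for every real analytic curve through the origin: apply it in the span of the derivatives and use Fubini's theorem. Theorem 1.1 covers $(t^{a_1},\dots,t^{a_d})$, $t>0$, with distinct positive real exponents, and the lacunary dilates of a helix.

**1.5.3.** The positive results follow from one criterion, Theorem 2.1. By Proposition 5.1(iii) it also contains the two main theorems of [14], now with maximal truncations. Theorem 1.4(a) with $n=d-1$ shows that the curvature assumption of [14] cannot be weakened to finite type.

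**1.5.4.** The examples in Theorem 1.4 are not real analytic. We do not settle the case of general real analytic submanifolds of dimension $n\ge2$. Nor do we discuss whether $L\log\log L$ can be lowered for particular operators.

Two changes to the method of [14] give access to high codimension. First, the $L^2$ kernel estimate is replaced by an $L^q$ smoothing estimate with $q$ close to $1$. Seeger and Wright [15] used such estimates in the Hardy space problem, and for curves they are provided by [11]. Second, we run a single greedy stopping time for all values of $f$ at once. It descends from the constructions in [5] and [14], but it also takes over the role of the Calderón–Zygmund decomposition, which makes the proof short.

The criterion and some preliminary lemmas are in §2, and the stopping time is in §3. The criterion is proved in §4 and applied in §5. The counterexamples are in §6.

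## 2. Admissible measures and tiles

Suppose that $\mathbb R^d=\mathbb R^{d_1}\times\dots\times\mathbb R^{d_r}$, with points $x=(x^1,\dots,x^r)$, and that $P$ leaves each factor invariant. Theorems 1.1 and 1.2 use only $r=1$, where this is no restriction. Let $\tau$ be the trace of $P$, and fix $a>0$ such that

$$\|\delta_{-s}\|\lesssim2^{-as},\qquad s\ge0. \tag{2.1}$$

For functions, $D_kh=2^{-k\tau}h(\delta_{-k}\cdot)$. We write $M_{HL}$ for the Hardy–Littlewood maximal operator adapted to the dilation group. It is bounded on $L^q$ for $q>1$, and $\sup_k|D_k\eta*h|\lesssim M_{HL}h$ for every Schwartz function $\eta$; see [16, Chapters I, II].

Let $\theta$ be smooth and nonincreasing on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\beta(t)=\theta(t)-\theta(2t)$, $\beta_0=\theta$, and $\beta_l=\beta(2^{-l}\cdot)$ for $l\ge1$. For $j\in\mathbb N_0^r$ let $|j|=\max_i j_i$ and define

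$$\widehat{\psi_j}(\xi)=\prod_{i=1}^r\beta_{j_i}(|\xi^i|),\qquad \widetilde\psi_j=\sum_{|j'-j|\le1}\psi_{j'} .$$

Then $\sum_j\widehat{\psi_j}=1$, $\psi_j=\psi_j*\widetilde\psi_j$, $\|\nabla\psi_j\|_1\lesssim2^{|j|}$, and

$$|\widetilde\psi_j(x)|\lesssim\prod_{i=1}^r2^{j_id_i}(1+2^{j_i}|x^i|)^{-d_i-1}. \tag{2.2}$$

Fix $m=(m_1,\dots,m_r)$ with $m_*=\min_i m_i>0$, an exponent $2\le p<\infty$, and $A\ge1$. We call a complex measure $\sigma$ *admissible* if the following two conditions hold.

**(A1)** The total variation of $\sigma$ is at most $A$, and $\sigma$ is supported in $S^1\times\dots\times S^r$. Here $S^i$ is a compact subset of $\{|x^i|\le A\}$ which, for every $0<\rho\le1$, can be covered by $A\rho^{-m_i}$ balls of radius $\rho$.

**(A2)** For all $j$ and $f$, $\ \|\sigma*\psi_j*f\|_p\le A(1+|j|)^A\,2^{-m\cdot j/p}\|f\|_p$.

For $r=1$, and without the factor $(1+|j|)^A$, these are essentially the hypotheses of the Hardy space theorem in [15].

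**Theorem 2.1.** *Let $\sigma_k$, $k\in\mathbb Z$, be admissible with the same $m,p,A$. Put $\mu_k=D_k\sigma_k$ and define $\mathcal M$, $T^*$ by (1.1). Then $\mathcal M$ is of weak type $L\log\log L$. If $\int d\sigma_k=0$ for all $k$, so is $T^*$.*

Until the end of §4 we assume the hypotheses of this theorem. Implicit constants depend only on $P$, the $d_i$, $m$, $p$ and $A$.

A *box of order $j$* is a product $Q=Q^1\times\dots\times Q^r$, where $Q^i$ is a half-open dyadic cube of side $2^{-j_i}$ in $\mathbb R^{d_i}$. The set $R=\delta_kQ$, labelled by $k$ and $j$, is a *tile of generation $k$ and order $j$*. Its *weight* is

$$w(R)=2^{m\cdot j}|R|.$$

The next lemma describes what happens when we pass to a lower or a higher generation. There is an exponential gain in both directions.

**Lemma 2.2.** *(i) If $R$ is a tile of generation $\kappa$, then*

$$\Big|\bigcup_{k\le\kappa}(R+\operatorname{supp}\mu_k)\Big|\lesssim w(R).$$

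*(ii) Suppose that $F\ge0$ and $\int_RF\le w(R)$ for all tiles $R$ of generation $\kappa$. Then for all $j$ and all integers $s\ge0$,*

$$\big\|(D_{\kappa+s}|\widetilde\psi_j|)*F\big\|_\infty\lesssim2^{m\cdot j-m_*\min\{|j|,as\}}.$$

**Proof.** Both parts use the inequality

$$\sum_im_i(j_i-as)_+\le m\cdot j-m_*\min\{|j|,as\}. \tag{2.3}$$

(i) After a dilation we may take $\kappa=0$. Let $R$ have order $j$, write $k=-s$, and let $S_k^i$ be the sets in (A1) for $\sigma_k$.

If $as\ge|j|$, then by (2.1) each $\delta_{-s}S_k^i$ lies in $\{|x^i|\le C2^{-j_i}\}$. Hence all the sets $R+\operatorname{supp}\mu_k$ with $as\ge|j|$ lie in one fixed dilate of $R$.

If $as<|j|$, use (A1) with $\rho=\min\{1,2^{as-j_i}\}$. By (2.1), the set $\delta_{-s}S_k^i$ is covered by $O(2^{m_i(j_i-as)_+})$ balls of radius $C2^{-j_i}$. So (2.3) gives $|R+\operatorname{supp}\mu_k|\lesssim2^{-m_*as}w(R)$, and we sum in $s$.

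(ii) We may take $\kappa+s=0$. Let $Q$ be a box of order $j$, and put $j_i'=\lceil(j_i-as)_+\rceil$. The $i$-th factor of a tile of generation $-s$ and order $j'$ has diameter $O(2^{-j_i})$. The tiles of this kind which meet $Q$ are therefore contained in a fixed dilate of $Q$. They are disjoint and cover $Q$, so that $\int_QF\lesssim2^{m\cdot j'}|Q|$. Now apply (2.3), and sum over the boxes of order $j$ using (2.2). ∎

The following lemma is a form of the Cotlar-type argument in [9].

**Lemma 2.3.** *Let $1<q\le2$, $\lambda>0$ and $b=2\sqrt r$. Let $(h_k)$ be a finite sequence in $L^q$ with $\widehat{h_k}$ supported in $\{\lambda/2\le|\delta_k^*\xi|\le b\lambda\}$. Then, uniformly in $\lambda$,*

$$\Big\|\sup_{K_1\le K_2}\Big|\sum_{k=K_1}^{K_2}h_k\Big|\Big\|_q\le C_q\Big(\sum_k\|h_k\|_q^q\Big)^{1/q}.$$

**Proof.** Isotropic dilations commute with the $\delta_k$, so we may assume $\lambda=1$. Choose Schwartz functions $\zeta$ and $\eta$ as follows. The function $\widehat\zeta$ equals $1$ on $\{1/2\le|\xi|\le b\}$ and is supported in $\{1/4\le|\xi|\le2b\}$. The function $\widehat\eta$ equals $1$ for $|\xi|\le2b$ and vanishes for $|\xi|\ge4b$.

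Take $N$ with $\|\delta_{-s}\|<1/(16b)$ for $s\ge N$. It suffices to treat $k$ in one residue class modulo $N$. The functions $\widehat\zeta(\delta_k^*\xi)$ then have disjoint supports. Thus the map $(h_k)\mapsto\sum_kD_k\zeta*h_k$ is bounded from $\ell^q(L^q)$ to $L^q$ for $q=1$ and $q=2$, and hence for $1<q<2$. It follows that $H=\sum_kh_k$ satisfies $\|H\|_q^q\lesssim\sum_k\|h_k\|_q^q$.

For $K$ in the residue class, the supports of the Fourier transforms give $\sum_{k\ge K}h_k=D_K\eta*H$. So the supremum in the lemma is $O(M_{HL}H)$. ∎

Fix $\phi\in C_c^\infty$ supported in the unit ball with $\int\phi=1$, and write $\phi_k=D_k\phi$. We also need the standard $L^2$ bounds, cf. [9].

**Lemma 2.4.** *$\mathcal M$ is bounded on $L^2$, and so is $T^*$ if the $\sigma_k$ have mean zero.*

**Proof.** The $L^p$ norm of a multiplier operator dominates the supremum of the multiplier. So (A2) gives $|\widehat{\sigma_k}(\xi)|\lesssim(1+|\xi|)^{-m_*/2p}$. In the mean zero case we also have $|\widehat{\sigma_k}(\xi)|\lesssim|\xi|$.

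Split $\mu_k*g$ by the multipliers $\beta(2^{-l}|\delta_k^*\xi|)$, $l\in\mathbb Z$. For fixed $l$ their supports have bounded overlap in $k$. By Lemma 2.3 with $q=2$ and Plancherel's theorem, the $l$-th piece of $T^*$ has norm $O(\min\{2^l,2^{-lm_*/2p}\})$, which is summable.

For $\mathcal M$, apply this argument to $\sigma_k-(\int d\sigma_k)\phi$, and use $\sup_k|\phi_k*g|\lesssim M_{HL}g$. ∎

## 3. The stopping time construction

In this section $f$ is a bounded Borel function with compact support.

**Proposition 3.1.** *There are disjoint Borel sets $E_\kappa$ and finite families $\mathcal R_\kappa$ of tiles of generation $\kappa$, $\kappa\in\mathbb Z$, such that $F_\kappa=f\mathbf 1_{E_\kappa}$ and $f_0=f-\sum_\kappa F_\kappa$ have the following properties.*

*(i) The tiles in $\mathcal R_\kappa$ cover $E_\kappa$, and $\sum_{R\in\mathcal R_\kappa}w(R)\le\|F_\kappa\|_1$.*

*(ii) For every tile $R$ of generation $\kappa+1$, $\ \int_R\sum_{\kappa'\le\kappa}|F_{\kappa'}|\le w(R)$.*

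*(iii) $|f_0|\le1$ almost everywhere.*

**Proof.** Call a tile $R$ *heavy* for a set $W$ if $\int_{R\cap W}|f|>w(R)$. A heavy tile meets the support of $f$, and its order satisfies $2^{m\cdot j}<\|f\|_\infty$. So in each generation only finitely many tiles can be heavy. Since $w(R)\ge2^{k\tau-d|j|}$ in generation $k$, there is $k_0$ such that no tile of generation greater than $k_0$ is heavy for $\mathbb R^d$. For $\kappa>k_0$ let $E_\kappa$ and $\mathcal R_\kappa$ be empty, and let $W_\kappa=\mathbb R^d$.

We now treat $\kappa=k_0,k_0-1,\dots$ in turn. Begin with $W=W_{\kappa+1}$. As long as some tile $R$ of generation $\kappa$ is heavy for $W$, put it in $\mathcal R_\kappa$ and replace $W$ by $W\setminus R$. No tile is chosen twice, so this process ends. Let $W_\kappa$ be the set that remains, and put $E_\kappa=W_{\kappa+1}\setminus W_\kappa$.

Each choice of a tile $R$ removes a set on which $|f|$ has integral greater than $w(R)$. This gives (i). If $\kappa'\le\kappa$ then $E_{\kappa'}\subset W_{\kappa+1}$, and no tile of generation $\kappa+1$ is heavy for $W_{\kappa+1}$. This gives (ii).

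Finally, $f_0$ is the restriction of $f$ to $\bigcap_\kappa W_\kappa$. So the averages of $|f_0|$ over tiles of order $0$ are at most $1$ in every generation. As $\kappa\to-\infty$ the diameters of these tiles tend to zero, and the step functions formed from the averages converge to $|f_0|$ in $L^1$. This gives (iii). ∎

For tiles of order $0$, property (ii) is a Carleson condition. It has the following consequence.

**Lemma 3.2.** *Let $\chi$ be the indicator function of a ball centered at the origin, and let $G=\sum_\kappa D_\kappa\chi*|F_\kappa|$. Then $\|G\|_2^2\le C_\chi\|f\|_1$.*

**Proof.** By (2.1), for $\kappa'\le\kappa$ we have $D_\kappa\chi*D_{\kappa'}\chi\lesssim D_{\kappa+1}\chi'$, where $\chi'$ is the indicator function of a fixed larger ball. Hence

$$\|G\|_2^2\lesssim\sum_\kappa\int|F_\kappa|\;\Big(D_{\kappa+1}\chi'*\sum_{\kappa'\le\kappa}|F_{\kappa'}|\Big)\,dx .$$

Any translate of the support of $D_{\kappa+1}\chi'$ meets boundedly many tiles of generation $\kappa+1$ and order $0$. By Proposition 3.1(ii) the convolution in parentheses is $O(1)$. ∎

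## 4. The main estimate

We prove Theorem 2.1. For a sequence $z=(z_k)$, let $\mathcal N(z)=\sup_k|z_k|$ when we treat $\mathcal M$, and $\mathcal N(z)=\sup_{K_1\le K_2}|\sum_{K_1}^{K_2}z_k|$ when we treat $T^*$. The first of these norms is dominated by the second, and both are dominated by the $\ell^1$ norm. By homogeneity it suffices to show

$$|\{\mathcal N(\mu_k*f)>5\}|\lesssim\int|f|\log\log(e^2+|f|)\,dx. \tag{4.1}$$

By monotone convergence we may assume that only finitely many $\sigma_k$ are nonzero. The operator is then continuous on $L^1$, so we may also assume that $f$ is bounded with compact support.

Apply Proposition 3.1, and set

$$g=f_0+\sum_\kappa\phi_\kappa*F_\kappa,\qquad B_\kappa=F_\kappa-\phi_\kappa*F_\kappa ,$$

so that $f=g+\sum_\kappa B_\kappa$. When $\mu_k$ acts on $B_{k-s}$ with $s\ge1$, we truncate $f$ at a height which is doubly exponential in $s$. Put

$$c=\frac{m_*a}{2p},\qquad\varepsilon=\frac{c}{2(r+A)},\qquad\Lambda_s=2^{2^{\varepsilon s}},$$

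and define

$$F_{\kappa,s}=F_\kappa\mathbf 1_{\{|f|\le\Lambda_s\}},\qquad B_{\kappa,s}=F_{\kappa,s}-\phi_\kappa*F_{\kappa,s},\qquad h_{k,s,j}=\mu_k*D_k\psi_j*B_{k-s,s}.$$

Then $\mu_k*f=I_k+II_k-III_k+IV_k+V_k+VI_k$, where

$$\begin{aligned}
I_k&=\mu_k*g, & II_k&=\sum_{\kappa\ge k}\mu_k*F_\kappa,\\
III_k&=\sum_{\kappa\ge k}\mu_k*\phi_\kappa*F_\kappa, & IV_k&=\sum_{s\ge1}\mu_k*(B_{k-s}-B_{k-s,s}),\\
V_k&=\sum_{s\ge1}\ \sum_{|j|\le as/2}h_{k,s,j}, & VI_k&=\sum_{s\ge1}\ \sum_{|j|>as/2}h_{k,s,j}.
\end{aligned}$$

The estimates below show that these series converge absolutely in $L^1$ or in $L^{p'}$.

**The exceptional set.** All the $II_k$ vanish outside

$$\mathcal O=\bigcup_\kappa\bigcup_{R\in\mathcal R_\kappa}\bigcup_{k\le\kappa}(R+\operatorname{supp}\mu_k).$$

By Lemma 2.2(i) and Proposition 3.1(i),

$$|\mathcal O|\lesssim\sum_\kappa\sum_{R\in\mathcal R_\kappa}w(R)\le\|f\|_1. \tag{4.2}$$

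**The $L^2$ estimates.** Proposition 3.1(iii) and Lemma 3.2 give $\|g\|_2^2\lesssim\|f\|_1$, so $I$ is controlled by Lemma 2.4.

For $s\ge0$ the measure $D_{-s}\sigma_{\kappa-s}$ is supported in $\{|x|\le C2^{-as}\}$. Hence $|\mu_{\kappa-s}*\phi_\kappa|\lesssim D_\kappa\chi$, with $\chi$ the indicator function of a fixed ball. In the mean zero case this improves to $|\mu_{\kappa-s}*\phi_\kappa|\lesssim2^{-as}D_\kappa\chi$. In both cases $\mathcal N(III)\lesssim G$, with $G$ as in Lemma 3.2. Thus

$$\|\mathcal N(I)\|_2^2+\|\mathcal N(III)\|_2^2\lesssim\|f\|_1. \tag{4.3}$$

**The $L^1$ estimates.** Since the $E_\kappa$ are disjoint,

$$\|\mathcal N(IV)\|_1\lesssim\sum_{s\ge1}\int_{|f|>\Lambda_s}|f|\,dx\lesssim\int|f|\log\log(e^2+|f|)\,dx. \tag{4.4}$$

This is the only step in which the iterated logarithm appears.

Next, (2.1) gives $\|\psi_j-\psi_j*\phi_{-s}\|_1\lesssim2^{|j|-as}$. Therefore $\|h_{k,s,j}\|_1\lesssim2^{|j|-as}\|F_{k-s}\|_1$, and

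$$\|\mathcal N(V)\|_1\lesssim\sum_{s\ge1}s^r2^{-as/2}\|f\|_1\lesssim\|f\|_1. \tag{4.5}$$

**The $L^q$ estimate.** Let $q=p'$. We claim that

$$\|\mathcal N(VI)\|_q^q\lesssim\|f\|_1. \tag{4.6}$$

Fix $s\ge1$ and $|j|>as/2$, and write

$$h_{k,s,j}=D_k(\sigma_k*\psi_j)*u,\qquad u=D_k\widetilde\psi_j*B_{k-s,s}.$$

Clearly $\|u\|_1\lesssim\|F_{k-s}\|_1$ and $\|u\|_\infty\lesssim\Lambda_s$. By Proposition 3.1(ii), the function $|F_{k-s}|$ satisfies the hypothesis of Lemma 2.2(ii) in generation $k-s+1$. That lemma, with $s-1$ in place of $s$, yields

$$\|u\|_\infty\lesssim\big\|(D_k|\widetilde\psi_j|)*|F_{k-s}|\big\|_\infty\lesssim2^{m\cdot j-m_*as/2}.$$

A convolution operator has the same norm on $L^p$ and on $L^q$, and this norm is unchanged by $D_k$. Combining (A2) with $\|u\|_q\le\|u\|_\infty^{1/p}\|u\|_1^{1/q}$, we obtain

$$\|h_{k,s,j}\|_q\lesssim e_{s,j}\|F_{k-s}\|_1^{1/q},\qquad e_{s,j}=(1+|j|)^A\min\big\{2^{-m_*as/2},\,2^{-m_*|j|}\Lambda_s\big\}^{1/p}.$$

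Since $j\neq0$, Lemma 2.3 applies to the sequence $(h_{k,s,j})_k$ with $\lambda=2^{|j|}$. It gives

$$\big\|\mathcal N\big((h_{k,s,j})_k\big)\big\|_q\lesssim e_{s,j}\Big(\sum_k\|F_{k-s}\|_1\Big)^{1/q}\le e_{s,j}\|f\|_1^{1/q}.$$

It remains to sum the $e_{s,j}$. Let $J_s=as+2^{\varepsilon s+1}/m_*$, and note that $J_s\lesssim2^{\varepsilon s}$. For $|j|\le J_s$ we use the first term in the minimum. For $|j|>J_s$ we use the second, together with $\Lambda_s\le2^{m_*|j|/2}$. The result is

$$\sum_je_{s,j}\lesssim J_s^{r+A}2^{-cs}+\sum_{|j|>J_s}(1+|j|)^A2^{-m_*|j|/2p}\lesssim J_s^{r+A}2^{-cs}\lesssim2^{-cs/2}.$$

Summing in $s$ proves (4.6).

If $x\notin\mathcal O$ and $\mathcal N(\mu_k*f)(x)>5$, then one of the five remaining terms exceeds $1$ at $x$. So (4.2)–(4.6) and Chebyshev's inequality imply (4.1). ∎

## 5. Estimates for curves and polynomial maps

The following smoothing estimates supply condition (A2) with $r=1$.

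**Proposition 5.1.** *(i) Let $p>\max\{2,2(d-1)\}$. There is $N=N(d)$ with the following property. Let $\gamma:I\to\mathbb R^d$ be a smooth curve on a fixed compact interval, with*

$$\|\gamma\|_{C^N}\le B,\qquad|\det(\gamma',\dots,\gamma^{(d)})|\ge1/B .$$

*Let $\sigma$ be the image under $\gamma$ of $\chi(t)\,dt$, where $\chi$ is smooth and supported in the interior of $I$. Then*

$$\|\sigma*\psi_j*f\|_p\le C(B,p,d,I)\,\|\chi\|_{C^N}\,2^{-j/p}\|f\|_p .$$

*(ii) If $\mu$ is a $C_c^\infty$ density on a curve of finite type, then $\|\mu*\psi_j*f\|_p\lesssim2^{-j/p}\|f\|_p$ for all sufficiently large finite $p$.*

*(iii) If $\mu$ is a $C_c^\infty$ density on a hypersurface whose Gaussian curvature $\mathcal K$ does not vanish to infinite order, then $\|\mu*\psi_j*f\|_p\lesssim2^{-j(d-1)/p}\|f\|_p$ for all sufficiently large finite $p$.*

**Proof.** For $d\ge3$, parts (i) and (ii) are theorems of Ko, Lee and Oh [11, Theorem 1.1 and Corollary 1.2]. The quantitative form (i) is the one proved in [11, §4]. The case $d=3$ goes back to [13] combined with [2], and the case $d=4$ to [1].

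For $d\le2$, part (i) follows from $|\widehat\sigma(\xi)|\lesssim|\xi|^{-1/2}$ by interpolation between $L^2$ and $L^\infty$. For $d=2$, part (ii) is a case of (iii).

For (iii), recall that $|\mathcal K|^{-\eta}$ is integrable with respect to $|\mu|$ for some $\eta>0$; see [14, (5.6)]. Thus $\mu=\sum_{l\ge-C}\mu^l$, where $\mu^l=\beta(2^l|\mathcal K|)\mu$ has total variation $O(2^{-\eta l})$. Stationary phase on pieces of diameter $2^{-Cl}$ gives $|\widehat{\mu^l}(\xi)|\lesssim2^{C'l}(1+|\xi|)^{-(d-1)/2}$. By interpolation, convolution with $\mu^l*\psi_j$ has norm

$$O\big(2^{2C'l/p-\eta l(1-2/p)}\,2^{-j(d-1)/p}\big)$$

on $L^p$. This is summable in $l$ when $p$ is large. ∎

**Proof of Theorem 1.1.** A compact piece of a curve satisfies (A1) with $r=1$ and $m=1$, and Proposition 5.1(ii) gives (A2). Apply Theorem 2.1 with $\sigma_k=\mu$. ∎

**Proof of Theorem 1.2.** After a linear change of coordinates, the components of $\Gamma$ are $t^{a_i}(1+O(t))$ with integers $1\le a_1<\dots<a_d$. Take $P=\operatorname{diag}(a_1,\dots,a_d)$.

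As $k\to-\infty$, the curves $\gamma_k(t)=\delta_{-k}\Gamma(2^kt)$ converge to $(t^{a_1},\dots,t^{a_d})$ in every $C^N$ norm on $1/4\le|t|\le4$. For the limit curve, the determinant in Proposition 5.1(i) is a nonzero multiple of a power of $t$. Hence there is $k_0\le-2$ such that the proposition applies uniformly to $\gamma_k$, $k\le k_0$, on both intervals.

For $k\le k_0$, let $\sigma_k$ and $\sigma_k^+$ be the images under $\gamma_k$ of $\beta(|t|)\,dt/t$ and $\beta(|t|)\,dt/|t|$. For $k>k_0$ set both equal to zero. These measures are uniformly admissible, the $\sigma_k$ have mean zero, and for $k\le k_0$

$$D_k\sigma_k*f(x)=\int f(x-\Gamma(t))\,\beta(2^{-k}|t|)\,\frac{dt}t .$$

Insert $1=\sum_k\beta(2^{-k}|t|)$ into the definitions of $M_\Gamma$ and $H_\Gamma^*$. A sharp truncation cuts only boundedly many of these pieces. Therefore

$$M_\Gamma f+H^*_\Gamma f\lesssim T^*f+\sup_k\,D_k\sigma_k^+*|f|+\int_{2^{k_0}\le|t|\le1}|f(\cdot-\Gamma(t))|\,\frac{dt}{|t|}. \tag{5.1}$$

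Theorem 2.1 applies to the first two terms, and the third is bounded on $L^1$. ∎

**Proof of Theorem 1.3.** Let $\gamma(t)=(t,\dots,t^D)$. We first treat the map

$$\Gamma^\circ(y)=(\gamma(y_1),\dots,\gamma(y_n))\in(\mathbb R^D)^n .$$

Take $r=n$ and $m=(1,\dots,1)$, and let $P$ act as $\operatorname{diag}(1,\dots,D)$ on each factor. Then $\delta_k\Gamma^\circ(y)=\Gamma^\circ(2^ky)$.

Let $\omega$ be smooth and supported in $[-2,2]^n$. We claim that the image $\sigma$ of $\omega(y)\,dy$ under $\Gamma^\circ$ is admissible. Condition (A1) is clear. For (A2), choose $\chi\in C_c^\infty((-\pi,\pi))$ equal to $1$ on $[-2,2]$, and expand

$$\omega(y)=\sum_{\nu\in\mathbb Z^n}c_\nu\prod_{l=1}^n\chi(y_l)e^{i\nu_ly_l},$$

with rapidly decreasing coefficients $c_\nu$. Each term gives a product measure, and $\psi_j$ is a tensor product. By Proposition 5.1(i) in each variable and Fubini's theorem, the term with index $\nu$ contributes $O(|c_\nu|(1+|\nu|)^{nN}2^{-m\cdot j/p})$ to the operator norm in (A2). This proves the claim.

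Take $\omega(y)=\beta(|y|)K(y)$ and $\omega(y)=\beta(|y|)|y|^{-n}$. The analogue of (5.1) holds without its last term, and Theorem 2.1 gives the assertion for $\Gamma^\circ$.

The general case follows by transference [3]. After a translation, $\Gamma=L\circ\Gamma^\circ$ with $L$ linear. Let $S$ be $M_\Gamma$ or $H_\Gamma^*$ with the restriction $\rho\le\rho_0$, and let $S^\circ$ be the corresponding operator for $\Gamma^\circ$. Put $Y_0=\sup_{|y|\le\rho_0}|\Gamma^\circ(y)|$ and

$$f_x(z)=f(x+Lz)\mathbf 1_{\{|z|\le Y+Y_0\}}.$$

Then $S^\circ f_x(z)=Sf(x+Lz)$ for $|z|\le Y$. Apply the inequality for $S^\circ$ to $f_x$ and integrate in $x$. With $\Phi(t)=t\log\log(e^2+t)$ this gives

$$Y^{nD}\,|\{Sf>\alpha\}|\le(Y+Y_0)^{nD}\int\Phi(C|f|/\alpha)\,dx .$$

Let $Y\to\infty$, and then $\rho_0\to\infty$. ∎

## 6. Surfaces for which $L\log L$ is optimal

We prove Theorem 1.4. Write $x=(x_1,x_2,x')$ and $y=(t,u,v)$. Both examples have the form

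$$\Gamma(t,u,v)=\big(t,\ t^2+c(t,u),\ t^3,\dots,t^{d-n+1},\ u,\ v\big). \tag{6.1}$$

The perturbation $c$ thickens the parabola in the $(x_1,x_2)$-plane. We arrange that, over a long run of scales, the thickness is inversely proportional to the length.

Choose integers $K_1\ge4$ and $K_{i+1}\ge2K_i$ such that $\Phi(t)\le4^{-i}t\log t$ for $t\ge2^{K_i}$. If $h\ge2^{K_i}$ and $\log h\lesssim iK_i$, then for each fixed $C\ge1$

$$\Phi(Ch)/h\lesssim_C i\,4^{-i}K_i. \tag{6.2}$$

Let $\chi_1\in C_c^\infty((1,2))$ equal $1$ on $[1.1,1.4]$. We may take $\chi_1$ nonnegative, or of mean zero.

**Proof of (a).** For $i\ge1$ write $K=K_i$, $N=2^K$ and $\epsilon=N^{-2i-2}$. Divide $[2^{-i},2^{1-i}]$ into $N$ equal intervals with centers $u_0,\dots,u_{N-1}$. Take $\eta\in C_c^\infty((-1/2,1/2))$ equal to $1$ on $[-1/4,1/4]$, and set

$$c_i(u)=\epsilon\sum_{l=0}^{N-1}l\,\eta\big(2^iN(u-u_l)\big).$$

Since $2^i\le N$, we have $\|c_i^{(s)}\|_\infty\le C_s\epsilon N^{1+2s}\le C_s/N$ for $s\le i$. Hence $c(u)=\sum_ic_i(u)$ is smooth. For each $l$, it equals $\epsilon l$ on a subinterval of $[2^{-i},2^{1-i}]$ of length $2^{-i-1}/N$, and these subintervals are disjoint.

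With this $c$, let $\Sigma$ be the image of (6.1). The $t$-derivatives of $\Gamma$, together with its first derivatives in $u$ and $v$, span $\mathbb R^d$ at every point. So $\Sigma$ is of finite type. Let $\mu$ be the image of $\chi_1(t)\chi_2(u,v)\,dt\,du\,dv$, where $\chi_2\in C_c^\infty$ is nonnegative and equals $1$ on $[0,1]^{n-1}$.

Fix $i$. Put $Y=2^dN$, $h=2^{i+4}N/\epsilon$, and

$$U=[-\epsilon,\epsilon]\times\bigcup_{b=0}^{2N-1}[\epsilon Nb-\epsilon,\ \epsilon Nb+\epsilon],\qquad f=h\,\mathbf 1_{U\times[-2Y,2Y]^{d-2}} .$$

Note that $|U|=8N\epsilon^2$. For $0\le k<K$, let $V_k$ be the set of all $(x_1,x_2)$ such that $2^{-k}x_1\in[1.2,1.3]$ and

$$|x_2-2^{-k}x_1^2-\epsilon z|<\epsilon/2\quad\text{for some }z\in2^k\mathbb Z\cap[N^2,2N^2).$$

The sets $V_k$ are disjoint, and each has area $\epsilon N^2/10$.

Let $x\in V_k\times[-Y,Y]^{d-2}$, with $z$ as above. If $f(x-2^{k'}\Gamma(y))\neq0$ and $t\in(1,2)$, then the first coordinate forces $k'=k$ and $t\in[1.1,1.4]$. Thus $Tf(x)=\mu_k*f(x)$, and the integrand defining this convolution is nonnegative.

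There are exactly $2^k$ integers $l\in[0,N)$ with $2^kl\equiv z \pmod N$. For each of them, $z-2^kl=Nb$ with $0\le b<2N$. Suppose that

- $c(u)=\epsilon l$ for such an $l$, with $u\in[0,1]$;
- $|t-2^{-k}x_1|\le2^{-k}\epsilon/8$;
- $v\in[0,1]^{n-2}$.

Then $|2^{-k}x_1^2-2^kt^2|\le\epsilon/2$, and so

$$|x_1-2^kt|\le\epsilon,\qquad|x_2-2^k(t^2+c(u))-\epsilon Nb|\le\epsilon .$$

Hence $f(x-2^k\Gamma(y))=h$. It follows that

$$\mu_k*f(x)\ge h\cdot\frac{2^{-k}\epsilon}4\cdot2^k\,\frac{2^{-i-1}}N=2 .$$

If $\mathcal M$ or $T$ were of weak type $\Phi(L)$ with constant $C\ge1$, we would get

$$K\,\frac{\epsilon N^2}{10}\,(2Y)^{d-2}\le\Phi(Ch)\,8N\epsilon^2\,(4Y)^{d-2}.$$

This says that $2^{-i}K_i\lesssim\Phi(Ch)/h$. Since $h\ge2^{K_i}$ and $\log h\lesssim iK_i$, it contradicts (6.2) for large $i$. ∎

**Proof of (b).** Let $\epsilon_i=2^{-2K_i(i+3)}$, and take $c(t,u)=u\,c_0(t)$ in (6.1), where

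$$c_0(t)=\sum_{i\ge1}\ \sum_{K_i\le k<2K_i}\epsilon_i4^k\chi_1(2^kt).$$

The terms have disjoint supports. For $s\le i$, the $s$-th derivative of the $i$-th block is at most $C_s2^{-2K_i}$. Hence $c_0$ is smooth and vanishes to infinite order at $0$.

Fix a large $i$, write $\epsilon=\epsilon_i$, and let $f=h\,\mathbf 1_{[-\epsilon,\epsilon]^2\times[-2,2]^{d-2}}$. For $\rho=2^{-k}$ with $K_i\le k<2K_i$, put

$$V_k=\Big\{(x_1,x_2):\ \frac{x_1}\rho\in[1.2,1.3],\quad\frac{\rho(x_2-x_1^2)}\epsilon\in\Big[\frac14,\frac34\Big]\Big\}.$$

These sets are disjoint, and each has area $\epsilon/20$.

Let $x\in V_k\times[-1,1]^{d-2}$. Consider the parameters $y$ with

$$|t-x_1|\le\epsilon/8,\qquad|u-\rho^2(x_2-x_1^2)/\epsilon|\le\rho^2/2,\qquad v\in[0,\rho]^{n-2}.$$

They form a set of measure $\epsilon\rho^n/4$ on which $t\approx|y|\approx\rho$. On this set $c_0(t)=\epsilon/\rho^2$, so $|x_2-t^2-uc_0(t)|\le\epsilon$ and $f(x-\Gamma(y))=h$. Hence $M_\Gamma f(x)\gtrsim h\epsilon$.

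Moreover, $f(x-\Gamma(y))\neq0$ forces $t\ge x_1-\epsilon>0$, where the kernel $t|y|^{-n-1}$ is positive. So also $H_\Gamma f(x)\gtrsim h\epsilon$.

Choose $h=C_n/\epsilon$ with $C_n$ so large that both operators exceed $1$ on these sets. A weak type $\Phi(L)$ inequality would give $K_i\epsilon\lesssim\Phi(Ch)\epsilon^2$, that is, $K_i\lesssim\Phi(Ch)/h$. This again contradicts (6.2). ∎
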